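\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathrm K}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Sgn}{Sgn}

\title[The codimension 2 transfer and the reduced $C^*$-index]{The codimension $2$ transfer for exact crossed products and its failure for the reduced $C^*$-index}
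\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kubota and Schick constructed a transfer between the K-theory groups of maximal group $C^*$-algebras which sends the Rosenberg index of a closed spin manifold $M$ to that of a suitable submanifold $N$ of codimension $2$. We construct such a transfer, under a weaker topological hypothesis, for every exact and Morita compatible crossed product. This includes the reduced $C^*$-algebra if $\pi_1(M)$ is exact.

We then show that the reduced version is false in general. There is a pair $N^4\subset M^6$ satisfying all the original hypotheses such that $\hat A(N)=2$, while the reduced Rosenberg index and the reduced higher signature of $M$ vanish. In particular, the reduced assembly map of a finitely presented group need not be rationally injective.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed spin manifold $M$ and a closed submanifold $N$ of codimension $2$. By work of Gromov and Lawson \cite{GL} and of Hanke, Pape and Schick \cite{HPS}, the Dirac operator of $N$ can rule out positive scalar curvature on $M$. Schick \cite{Schick} conjectured that every obstruction of this kind is visible in the Rosenberg index $\alpha(M)$. This index depends on a choice of completion of the group ring. For the maximal completion one has the following result of \cite{Kubota1} and \cite[Theorems 1.2 and 1.3]{KS}.

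\begin{theorem}[Kubota, Kubota--Schick]\label{thm:KS}
Let $N\subset M$ be closed connected manifolds, with $N$ of codimension $2$ and with trivial normal bundle. Suppose that $\pi_1(N)\to\pi_1(M)$ is injective and $\pi_2(N)\to\pi_2(M)$ is surjective. Then there is a homomorphism
\[\K_*(C^*_{\max}\pi_1(M))\to \K_{*-2}(C^*_{\max}\pi_1(N))\]
which sends $\alpha(M)$ to $\alpha(N)$ if $M$ is spin, and the higher signature $\Sgn(M)$ to $2\Sgn(N)$ if $M$ is oriented.
\end{theorem}

Kubota later extended this transfer to secondary invariants and to unconditional Banach algebras \cite{Kubota2}. There are versions in generalized group homology by Nitsche, Schick and Zeidler \cite{NSZ} and in L-theory by Luo \cite{Luo}. Non-vanishing of $\alpha(M)$ is a stronger statement the smaller the completion is. In codimension $1$ the transfer exists for the reduced $C^*$-algebra \cite{Zeidler,NSZ}. In codimension $2$ it is natural to ask how far the completion can be decreased.

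Our first result covers every exact and Morita compatible crossed product $\rtimes_\tau\Gamma$ in the sense of Baum, Guentner and Willett \cite[Section 3]{BGW}. The maximal crossed product is one of these. There is a smallest one, $\rtimes_{\mathcal E}$, which appears in the reformulated Baum--Connes conjecture and equals the reduced one if $\Gamma$ is exact. We write $C^*_\tau\Gamma=\C\rtimes_\tau\Gamma$. For a subgroup $\pi\subset\Gamma$, let $C^*_\tau\pi$ be the full corner of $C_0(\Gamma/\pi)\rtimes_\tau\Gamma$ at the trivial coset. This is a completion of $\C\pi$, and it is the maximal or the reduced one if $\tau$ is.

\begin{theorem}\label{thm:A}
Let $N\subset M$ be closed connected manifolds, with $N$ of codimension $2$. Let $\pi$ be the image of $\pi_1(N)$ in $\Gamma=\pi_1(M)$, and lift $N$ to $\bar M=\pi\backslash\tilde M$. Suppose that
\begin{itemize}
\item[(S)] $N=u^{-1}(0)$ for a smooth map $u\colon\bar M\to\C$ with regular value $0$.
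\end{itemize}
Then for every exact and Morita compatible $\tau$ there is a homomorphism
\[\rho^\tau_{M,N}\colon\K_*(C^*_\tau\Gamma)\to\K_{*-2}(C^*_\tau\pi)
\quad\text{with}\quad
\rho^\tau_{M,N}\langle\xi,[\cV_M]\rangle=\langle\xi\cap\mathrm{Th},[\cV_N]\rangle\]
for all $\xi\in\K_*(M)$. Here $\cV_M$ and $\cV_N$ are the Mishchenko bundles with fibres $C^*_\tau\Gamma$ and $C^*_\tau\pi$, and $\mathrm{Th}$ is the Thom class of the normal bundle, framed by $u$.

In particular, $\rho^\tau_{M,N}\alpha_\tau(M)=\alpha_\tau(N)$ if $M$ is spin, and $\rho^\tau_{M,N}\Sgn_\tau(M)=2\Sgn_\tau(N)$ if $M$ is oriented.
\end{theorem}

The hypotheses of Theorem \ref{thm:KS} imply (S). Indeed, they make $(\bar M,N)$ $2$-connected. So $H^2(\bar M\setminus(N\times\mathring D^2),N\times S^1;\Z)=0$ by excision, and the projection $N\times S^1\to S^1$ extends over the complement of the tube.

The statement one would most like to have is Theorem \ref{thm:KS} for the reduced $C^*$-algebra of an arbitrary fundamental group. Our main result disproves it, even rationally.

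\begin{theorem}\label{thm:B}
There are a closed connected spin $6$-manifold $M$ and a closed connected $4$-dimensional submanifold $N$ with trivial normal bundle such that:
\begin{enumerate}
\item $\pi_1(N)\to\Gamma=\pi_1(M)$ is injective, and $\pi_2(M)=0$;
\item $\hat A(N)=2$, and $\alpha_r(N)$ and $\Sgn_r(N)$ have infinite order in $\K_0(C^*_r\pi_1(N))$;
\item the reduced Rosenberg index $\alpha_r(M)$ vanishes, in real and hence in complex K-theory, and $\Sgn_r(M)=0\in\K_0(C^*_r\Gamma)$.
\end{enumerate}
\end{theorem}

Thus the reduced Rosenberg index does not contain the Gromov--Lawson codimension $2$ obstruction. On the other hand, $\alpha_{\mathcal E}(M)$ has infinite order by Theorem \ref{thm:A}. Recall that a group is of type $F_3$ if it is the fundamental group of a finite complex with vanishing $\pi_2$.

\begin{corollary}
There is a group $\Gamma$ of type $F_3$ for which neither the assembly map $\K_0(B\Gamma)\to\K_0(C^*_r\Gamma)$ nor the map $\K_0(C^*_{\mathcal E}\Gamma)\to\K_0(C^*_r\Gamma)$ is rationally injective.
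\end{corollary}

The proof of Theorem \ref{thm:A} builds on the flat Calkin algebra bundle of \cite{KS} and its description by cocycles in \cite{Kubota2}. An analogous passage to exotic completions, for the strong Novikov conjecture in low degrees, is due to Antonini, Buss, Engel and Siebenand \cite{ABES}.

The closest precedent for Theorem \ref{thm:B} is OpenAI's recent example \cite{OA1} of a finitely generated torsion-free group in whose reduced $C^*$-algebra the Bott class of a homologically essential torus vanishes. Finite presentation is not obtained there, and the torus is detected by a cohomology class with trivial coefficients. We need a finitely presented group, and the torus has to be detected by a framed submanifold as in Theorem \ref{thm:KS}.

The general plan of Section \ref{sec:group} is that of \cite{OA1}. It uses a covering of an infinite tower of expanders, graphical small cancellation in the sense of Gromov and Osajda \cite{Gromov,Osajda}, a splitting into sheets and a forest, and a swindle along a sequence of groups. Our new device is to attach to the edges projections from finite subgroups which are pairwise free where needed. This removes the sharp bound on the number of labels required in \cite{OA1}. It makes the construction computable and allows the covering group to have $\Z^2$ as a direct factor. Groups with torsion are also used in the counterexample to surjectivity in \cite{OA2}. No result of \cite{OA1,OA2} is used below.

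\section{Proof of the transfer theorem}

We may assume that $u$ is the projection to $D^2$ on a tube $N\times D^2\subset\bar M$ which embeds in $M$, and that $|u|=1$ elsewhere. Let $\T$ be the dual group of $\Z$, and set
\[I=C_0(\Gamma/\pi\times\T),\qquad A=C_b(\Gamma/\pi\times\T),\qquad Q=A/I.\]
Exactness of $\tau$ gives a boundary map $\partial\colon\K_*(Q\rtimes_\tau\Gamma)\to\K_{*-1}(I\rtimes_\tau\Gamma)$. We use three standard facts.

\begin{enumerate}
\item For a $\Gamma$-algebra $D$, let $D_M$ be the algebra of sections of $\tilde M\times_\Gamma D$. It acts by left multiplication on the bundle $\tilde M\times_\Gamma(D\rtimes_\tau\Gamma)$. Embedding the Mishchenko bundle in a trivial bundle turns this action into a homomorphism $D_M\to M_k(C(M)\otimes (D\rtimes_\tau\Gamma))$, natural in $D$. The induced maps $j_D\colon\K_*(D_M)\to\K^*(M;D\rtimes_\tau\Gamma)$ therefore commute with boundary maps.
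\item Pairing with $\xi\in\K_*(M)$ is natural in the coefficient algebra. It commutes with boundary maps up to a sign depending only on degrees.
\item Evaluation at the points of $\T$ defines a homomorphism $I\rtimes_\tau\Gamma\to C(\T)\otimes(C_0(\Gamma/\pi)\rtimes_\tau\Gamma)$. Take the K\"unneth component of the generator $[z]\in\K^1(\T)$ and pass to the full corner. This gives $\sigma\colon\K_*(I\rtimes_\tau\Gamma)\to\K_{*-1}(C^*_\tau\pi)$.
\end{enumerate}

We have $I_M=C_0(\bar M\times\T)$, $A_M=C(Z)$ and $Q_M=C(\partial Z)$. Here $Z$ is the fibrewise Stone--\v Cech compactification of $\bar M\times\T\to M$, and $\partial Z$ is its part at infinity. Put $O=N\times\mathring D^2\times\T\subset Z$. Let $\mathcal P\to S^1\times\T$ be the Poincar\'e line bundle, which is flat with holonomy $z$ along $S^1\times\{z\}$.

\begin{lemma}\label{lem:line}
The bundle $(u\times\mathrm{id})^*\mathcal P$ extends to a line bundle $\cL$ on $Z\setminus O$. There are unitaries $c_g\in Q$, with $c_{gh}=c_g\,g(c_h)$, such that the sections of $\cL|_{\partial Z}$ are the continuous maps $l\colon\tilde M\to Q$ with $l(gx)=c_g\,g(l(x))$.
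\end{lemma}

\begin{proof}
Cover $M$ by finitely many small convex balls. All but finitely many lifts of each ball to $\bar M$ miss the tube. On the product of each such lift with $\T$, choose a unit section which is flat along the lift.

The transition functions are constant along the lifts of the intersections of two balls. They are thus bounded continuous functions on $\Gamma/\pi\times\T$, defined off finitely many cosets, and they extend to the compactification. This defines $\cL$. At infinity the transition functions are constant unitaries of $Q$. So $\cL|_{\partial Z}$ is a flat bundle over $M$ of free rank one modules over the flat algebra bundle $\tilde M\times_\Gamma Q$. Its holonomy has the form $q\mapsto c_g\,g(q)$.
\end{proof}

\begin{lemma}\label{lem:cocycle}
The representation $g\mapsto c_gg$ extends to a $*$-homomorphism $\rho\colon C^*_\tau\Gamma\to Q\rtimes_\tau\Gamma$.
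\end{lemma}

\begin{proof}
Let $\mathbb K$ be the compact operators on $\ell^2\Gamma\otimes\ell^2\mathbb N$, with the action induced by the regular representation $\lambda$. Morita compatibility says that $(x\otimes k)g\mapsto xg\otimes k\lambda_g$ is an isomorphism $(D\otimes\mathbb K)\rtimes_\tau\Gamma\cong(D\rtimes_\tau\Gamma)\otimes\mathbb K$ for every $D$.

The diagonal unitary multiplier $w=\sum_hc_h^*\otimes e_{hh}$ of $Q\otimes\mathbb K$ satisfies $g(w)=c_gw$. Since $c_g$ is central, $k\mapsto w(1\otimes k)w^*$ is an equivariant homomorphism $\mathbb K\to Q\otimes\mathbb K$. Apply $\rtimes_\tau\Gamma$ and then conjugate by $w^*$. The result sends $kg$ to $(c_g\otimes k)g$. Under the isomorphisms above, it becomes a $*$-homomorphism $C^*_\tau\Gamma\otimes\mathbb K\to(Q\rtimes_\tau\Gamma)\otimes\mathbb K$ with $g\otimes k\mapsto c_gg\otimes k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
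By Lemma \ref{lem:line} we have $\rho_*[\cV_M]=j_Q[\cL|_{\partial Z}]$. Hence $\partial\rho_*[\cV_M]=j_I\partial[\cL|_{\partial Z}]$.

Since $\cL$ is defined on all of $Z\setminus O$, the class $\partial[\cL|_{\partial Z}]$ is the extension by zero of the boundary of $[\cL]$ in $\K^1_c(O)$. The latter can be computed on the closure of $O$, on whose boundary $\cL$ is pulled back from $\mathcal P$. The boundary of $[\mathcal P]$ generates $\K^1_c(\mathring D^2\times\T)\cong\Z$. Therefore $\partial[\cL|_{\partial Z}]=\pm\mathrm{Th}\times[z]$.

Over the tube in $M$, the structure group of $\tilde M$ reduces to $\pi$, and the tube in $\bar M$ corresponds to the trivial coset. It follows that
\[\sigma\partial\rho_*[\cV_M]=\pm\,\mathrm{Th}\cdot[\cV_N]\in\K^0(M;C^*_\tau\pi).\]
Now pair with $\xi$ and put $\rho^\tau_{M,N}=\pm\sigma\partial\rho_*$. The last assertions follow because the cap product with $\mathrm{Th}$ sends the Dirac class of $M$ to that of $N$, and the signature class of $M$ to twice that of $N$; see \cite[Section 2]{KS}.
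\end{proof}

\section{Proof of the counterexample}

From now on, Hilbert spaces and $C^*$-algebras are real. Write $\Z^2=\langle a,b\rangle$ and $\beta=[a]\times[b]\in\KO_2(C^*\Z^2)$. Up to sign, $\beta$ is the Rosenberg index of $T^2$ with the product of the bounding spin structures.

The following notion records the fundamental groups of the complement of a submanifold and of the submanifold itself, together with the meridian.

\begin{definition}
A \emph{filling triple} $(\hat G,\pi,\mu)$ consists of a group $\hat G$ and a subgroup $\pi\times\langle\mu\rangle\cong\pi\times\Z$ with two properties. The homotopy pushout
\[B\hat G\cup_{B\pi\times S^1}(B\pi\times D^2)\]
is aspherical, and $\pi$ injects into its fundamental group $G=\hat G/\ncl{\mu}$. We say that the triple \emph{fills to} $G$.
\end{definition}

For example, the free group on $\hat a,\hat b$, with $\pi=1$ and $\mu=[\hat a,\hat b]$, fills to $\Z^2$. The key to Theorem \ref{thm:B} is the following result, proved in Section \ref{sec:group}.

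\begin{theorem}\label{thm:group}
There is a filling triple $(\hat G,\pi,\mu)$, filling to $G$, such that:
\begin{enumerate}
\item $\hat G$ is finitely generated and recursively presented, and $\pi$ is generated by a computable sequence of words;
\item $\mu=[\hat a,\hat b]$ for some $\hat a,\hat b\in\hat G$, and the resulting homomorphism $\Z^2\to G$ sends $\beta$ to $0\in\KO_2(C^*_rG)$.
\end{enumerate}
\end{theorem}

Property (2) survives when $G$ is enlarged. We use this to improve the finiteness properties.

\begin{lemma}\label{lem:ops}
Suppose that $(\hat G,\pi,\mu)$ fills to $G$.
\begin{enumerate}
\item For an epimorphism $G'\to G$, the triple $(\hat G\times_GG',\pi\times_GG',(\mu,1))$ fills to $G'$.
\item If a subgroup $S\subset\hat G$ injects into $G$ and into a group $U$, then $(\hat G*_SU,\pi,\mu)$ fills to $G*_SU$.
\item If $\pi\subset\pi'$, then $(\hat G*_{\pi\times\Z}(\pi'\times\Z),\pi',\mu)$ fills to $G*_\pi\pi'$.
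\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pull the decomposition of $BG$ back along the fibration $BG'\to BG$. In (2) and (3) the new pushouts are $BG\cup_{BS}BU$ and $BG\cup_{B\pi}B\pi'$. These are aspherical because the amalgamated subgroups inject.
\end{proof}

The next statement is a special case of theorems of Bartholdi and Mikhailov \cite{BM} and of OpenAI \cite{OA3}. Since these are recent preprints, we include an argument, with no claim of novelty.

\begin{proposition}\label{prop:F3}
Every finitely presented group embeds in a group of type $F_3$.
\end{proposition}

\begin{proof}
Let $U$ be a finitely presented group containing all finitely presented groups \cite{Higman}. Let $Z$ be a finite based simplicial $2$-complex with $\pi_1Z=U$. For each of the nine lines $\ell$ (rows and columns) of a $4\times5$ array, take the product $Z^\ell$. Form a finite complex $Y$ by identifying all nine diagonals and, for each entry of the array, its two coordinate axes. Let $\delta\colon Z\to Y$ be the diagonal. Summing over the axes by rows and by columns gives $4\delta_*=5\delta_*$ on $\pi_2$, so $\delta$ is zero on $\pi_2$.

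We claim that $\delta$ is injective on $\pi_1$. Consider the simple complex of groups on the cone over the incidence graph of entries and lines, with $U$ at the apex, $U^2$ at each entry and $U^\ell$ at each line $\ell$. Here $U$ is included diagonally, and $U^2$ as the tuples which are constant off the entry. Give each triangle the angle $\pi/2$ at its entry and $\pi/4$ at its other vertices.

The links of the local developments have girth at least $4$ at the entries and girth $8$ at the apex. At a line, a cycle of length $4$ or $6$ would give two or three non-constant tuples, from the groups of distinct entries, with constant product. Comparing one of these entries with a further entry of the line shows that this is impossible. So the complex is non-positively curved, and $U$ injects into its colimit \cite[Theorem II.12.28]{BH}. Since $\pi_1Y$ maps compatibly to this colimit, the claim follows.

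Choose an embedding $\pi_1Y\to U$. It is realized by a map $Y^{(3)}\to Z'$, where $Z'$ is $Z$ with finitely many $3$-cells attached. The composite with $\delta$ is zero on $\pi_2$, so it extends to $f\colon Z'\to Z'$. The map $f$ is injective on $\pi_1$. It is zero on $\pi_2$ because $\pi_2Z\to\pi_2Z'$ is onto. Hence the mapping torus of $f$ is a finite complex with $\pi_2=0$ whose fundamental group contains $U$.
\end{proof}

\begin{proposition}\label{prop:finite}
There is a filling triple $(\hat\Gamma,\pi,\mu)$ with property (2) of Theorem \ref{thm:group} such that $\hat\Gamma$ is of type $F_3$ and $\pi$ is finitely presented.
\end{proposition}

\begin{proof}
Start with the triple of Theorem \ref{thm:group}. The group $\pi$ has a recursive presentation on its given generators. By \cite{HNN} it embeds computably in a finitely generated recursively presented group. By Higman's theorem \cite{Higman}, every such group embeds in a finitely presented one. After applying Lemma \ref{lem:ops}(3), we may thus assume that $\pi$ is finitely presented, while $\hat G$ is still finitely generated and recursively presented.

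Given an embedding $\iota\colon\hat G\to U$, let $\iota'\colon\hat G\to U'$ be a second copy of it. Put
\[\hat G'=(\hat G\times U)*_{\hat G}U',\]
where $\hat G$ is embedded by $(\mathrm{id},\iota)$ and $\iota'$. This copy of $\hat G$ injects into $G\times U$. By Lemma \ref{lem:ops}(1) and (2), the triple $(\hat G',\pi\times U,\mu)$ fills to a group containing $G$. We apply this construction twice.

First take $U$ finitely presented. Then $\hat G'$ is finitely presented. Indeed, add to $U*U'$ finitely many generators $s$ of $\hat G$, commuting with $U$ and satisfying $s\,\iota(s)=\iota'(s)$. These relations imply $w\,\iota(w)=\iota'(w)$ for every word $w$ in the $s$, and hence all relations of $\hat G$.

So we may assume that $\hat G$ is finitely presented, and take $U$ of type $F_3$. Realize $\iota$ by a map $Z\to Y$ of finite complexes with $\pi_2Y=0$. The double mapping cylinder of $Z\times Y\leftarrow Z\to Y$ is finite and has fundamental group $\hat G'$. Its universal cover is a tree of simply connected spaces. The map $H_2(\tilde Z)\to H_2(\tilde Z\times\tilde Y)$ is onto and $H_2(\tilde Y)=0$, so this cover has $H_2=0$ by Mayer--Vietoris. Thus $\hat G'$ is of type $F_3$.
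\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $(\hat\Gamma,\pi,\mu)$ be as in Proposition \ref{prop:finite}, filling to $\Gamma$. Let $N_0$ be a K3 surface, mapped to a point of $B\pi$. Surgeries on $0$- and $1$-spheres give a spin bordism $Z\to B\pi$ from $N_0$ to a connected $N$ with $\pi_1(N)=\pi$. Put
\[M^\circ=\bigl((T^2\setminus\mathring D^2)\times N_0\bigr)\cup_{S^1\times N_0}(S^1\times Z).\]
Map the first part to $B\hat\Gamma$ using $\hat a$ and $\hat b$, and the second part using $\langle\mu\rangle\times\pi$.

By spin surgeries on $0$- and $1$-spheres in the interior of $M^\circ$, arrange that $\pi_1(M^\circ)=\hat\Gamma$. Since $\hat\Gamma$ is of type $F_3$, the module $\pi_2(M^\circ)$ is then finitely generated. Since $M^\circ$ is spin and of dimension $6$, finitely many surgeries on $2$-spheres kill it. Now set $M=M^\circ\cup(D^2\times N)$. We have a map of pairs $(M,M^\circ)\to(B\Gamma,B\hat\Gamma)$. By van Kampen's theorem, $\pi_1(M)=\Gamma$, and this group contains $\pi_1(N)=\pi$.

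Take homology with coefficients in $\Z\Gamma$. The map $H_j(M^\circ)\to H_j(B\hat\Gamma)$ is bijective for $j\le2$. By the Thom isomorphism, $H_j(M,M^\circ)\to H_j(B\Gamma,B\hat\Gamma)$ is the map $H_{j-2}(N)\to H_{j-2}(B\pi)$, which is bijective for $j\le3$. The five lemma gives
\[\pi_2(M)=H_2(M;\Z\Gamma)\cong H_2(B\Gamma;\Z\Gamma)=0.\]

By bordism invariance, $\alpha_r(N)=2[1]$ and $\Sgn_r(N)=-16[1]$ in complex K-theory. The canonical trace shows that both have infinite order. The traces of the surgeries and $D^2\times Z$ show that $M$ is spin bordant over $B\Gamma$ to $T^2\times N_0\to T^2\to B\Gamma$. So $\alpha_r(M)$ is, up to sign, the product of the image of $\beta$ with $\alpha(N_0)\in\KO_4(\R)$. Likewise, $\Sgn_r(M)$ is a multiple of the complexified image of $\beta$. Both vanish.
\end{proof}

\section{Construction of the group}\label{sec:group}

It remains to prove Theorem \ref{thm:group}. We first describe operators which kill $\beta$ by a swindle. We then build groups whose reduced $C^*$-algebras contain these operators up to an arbitrarily small error.

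\subsection*{The swindle}

Let $W$ be the $\F_2$-vector space with basis $w_1,w_2,\dots$, and let $W_n$ be the span of $w_1,\dots,w_n$. For $n\ge0$, let $h_n$ be the automorphism which permutes $w_{n+1}$, $w_{n+2}$, $w_{n+1}+w_{n+2}$ cyclically and fixes the other basis vectors. Let $H_0$ be the group generated by the $h_n$. Put $H=\Z^2\times H_0$, with $\Z^2$ acting trivially on $W$.

Let $p_n\in\R[W]$ be the averaging projection of $W_n$, and put $r_n=p_n-p_{n+1}$. The element $h_n$ commutes with $p_n$ and permutes the three non-trivial characters of $W_{n+2}/W_n$ cyclically. One of these corresponds to $r_{n+1}$ and the other two to $r_n$. Hence
\begin{equation}\label{eq:halve}
r_n=h_nr_{n+1}h_n^{-1}+h_n^{-1}r_{n+1}h_n .
\end{equation}

Given a homomorphism $W\rtimes H\to G$ and an integer $n_0$, consider the following operators on $\cK=\bigoplus_{n\ge n_0}p_n\ell^2G$:
\[\mathsf a=\bigoplus a,\quad\mathsf b=\bigoplus b,\quad\mathsf c=\bigoplus a^{2^{n-n_0}},\quad\mathsf h=\bigoplus h_n,\quad(\mathsf s\eta)_n=\eta_{n+1}.\]
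Put $P=1-\mathsf s^*\mathsf s$, $R=1-\mathsf s\mathsf s^*$ and $R'=\mathsf sR\mathsf s^*$. Then $P$ projects onto the first summand, $R=\bigoplus r_n$ and $R'=\bigoplus r_{n+1}$. The following relations hold for all $G$ and $n_0$.
\begin{itemize}
\item[(R)] The elements $\mathsf a,\mathsf b,\mathsf c,\mathsf h$ are commuting unitaries. The elements $P,R,R'$ are commuting projections which commute with $\mathsf a,\mathsf b,\mathsf c$. The element $\mathsf s$ commutes with $\mathsf a$ and $\mathsf b$. Finally,
\[\mathsf s\mathsf c=\mathsf c^2\mathsf s,\qquad\mathsf cP=\mathsf aP,\qquad R=\mathsf hR'\mathsf h^*+\mathsf h^*R'\mathsf h.\]
\end{itemize}
For a unitary $v$ and a projection $p$ which commute with each other and with $\mathsf b$, let $[v;p]$ be the image of $\beta$ under $a\mapsto vp$, $b\mapsto\mathsf bp$.

\begin{lemma}\label{lem:swindle}
In any unital $C^*$-algebra with elements satisfying \textup{(R)}, we have $[\mathsf a;RP]=0$ and $[\mathsf a;P]=0$.
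\end{lemma}

\begin{proof}
The class $[v;p]$ is additive in $p$, and $[v^2;p]=2[v;p]$. Conjugation by $\mathsf h$ and by $\mathsf s$ gives
\[[\mathsf c;R]=2[\mathsf c;R']=[\mathsf c^2;R']=[\mathsf c;R(1-P)].\]
So $[\mathsf a;RP]=[\mathsf c;RP]=0$. In the same way $[\mathsf a;R]=2[\mathsf a;R(1-P)]=2[\mathsf a;R]$, so $[\mathsf a;R]=0$. Finally, conjugation by $\mathsf s$ gives $[\mathsf a;1-P]=[\mathsf a;1-R]$, whence $[\mathsf a;P]=[\mathsf a;R]=0$.
\end{proof}

\subsection*{A coloured tower of expanders}

The construction depends on an integer $d$, which will tend to infinity. The integer $n_0\ge d$ is always taken sufficiently large in terms of $d$. Edges of graphs are oriented, from $e_-$ to $e_+$. Paths may traverse edges in either direction, and a path is \emph{reduced} if it does not backtrack.

The matrices $u_1=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $u_2=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group. Its subgroup of words of even length has the basis $g_1=u_1^2$, $g_2=u_2^2$, $t=u_1u_2$. The group $\langle g_1,g_2\rangle$ is Zariski dense and surjects onto each $\SL_2(\Z/3^i)$. By Bourgain and Varj\'u \cite[Theorem 1]{BV}, the congruence quotients of a finitely generated Zariski dense subgroup of $\SL_2(\Z)$ form an expander family. So there is an absolute constant $\varepsilon\in(0,1)$ such that the average of the translations by $g_1^{\pm1},g_2^{\pm1}$ is at most $1-\varepsilon$ on the functions of mean zero on $\SL_2(\Z/3^i)$, for all $i$.

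Our \emph{letters} are the $2d$ \emph{mixing letters} $t^jg_1t^{-j}$ and $t^jg_2t^{-j}$, $1\le j\le d$, together with the elements $t^{-j}g_1t^j$, $1\le j\le33$. The latter are named $\mathtt a,\mathtt b,\mathtt c,\mathtt h,\mathtt k,\mathtt s_0,\dots,\mathtt s_{27}$. The letters freely generate a free group.

For $n\ge n_0$ put $i(n)=\lfloor\log_3n\rfloor$ and $Y_n=\SL_2(\Z/3^{i(n)})$, so that $n\le|Y_n|\le n^3$. Let $\bar E$ be the graph with vertex set $\coprod_{n\ge n_0}Y_n$ and the following edges. We call $Y_n$ the \emph{level} $n$.
\begin{itemize}
\item For each letter $g$ other than the $\mathtt s_j$, there is an edge with letter $g$ from $v\in Y_n$ to $vg\in Y_n$.
\item There is an edge with letter $\mathtt s_{j(v)}$ from $v\in Y_{n+1}$ to $\bar v\,\mathtt s_{j(v)}\in Y_n$, where $\bar v$ is the reduction of $v$. Here $j(v)=0$ if $i(n+1)=i(n)$. Otherwise $j$ numbers each fibre of the reduction lexicographically from $1$ to $27$.
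\end{itemize}
No vertex has two outgoing, or two incoming, edges with the same letter.

Let $\mathsf M_n$ be the average of the translations of $\ell^2Y_n$ by the mixing letters and their inverses. Let $\Pi_n$ be the projection onto the constants. Since $\mathsf M_n$ is an average of conjugates of the operator above,
\begin{equation}\label{eq:gap}
\mathsf M_n\le1-\varepsilon+\varepsilon\Pi_n .
\end{equation}

A cycle in levels $\ge n/2$ spells a non-trivial element of $\SL_2(\Z)$ which is congruent to $1$ modulo an integer larger than $n/6$. So its length is at least a positive constant, depending on $d$, times $\log n$. For a vertex $v$ of level $n$, call the subgraph induced on the ball of radius $\kappa\log n$ about $v$ the \emph{standard ball} about $v$. We fix a rational $\kappa=\kappa(d)>0$ so small that, for large $n_0$, this ball is a tree with at most $\sqrt n$ vertices, all in levels between $n/2$ and $2n$. The same then holds in every covering of $\bar E$.

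A colouring of the vertices of $\bar E$ with finitely many colours defines a finite graph $K$. Its vertices are the colours which occur, and its edges are the triples (colour of $e_-$, letter of $e$, colour of $e_+$). The map $\bar E\to K$ is a surjective immersion. A reduced path in $\bar E$, or in a covering of $\bar E$, is a \emph{piece} if its image in $K$ has at least two lifts to $\bar E$. The next lemma follows the method of Osajda \cite{Osajda}.

\begin{lemma}\label{lem:colour}
There is a computable colouring with at most $n_0^4$ colours such that:
\begin{enumerate}
\item each vertex of level $n_0$ has a colour of its own;
\item every concatenation of at most $20$ pieces and edges which starts at a vertex $v$ stays in the standard ball about $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\ge i(n_0)-1$, let $\Theta_i$ be the subgraph induced on the levels $n$ with $i(n)\in\{i,i+1\}$. Put $\ell_i=\lfloor\kappa i/100\rfloor\ge1$. Regard the $\Theta_i$ as disjoint graphs. We successively choose colourings $c_i$ of $\Theta_i$ with $q=q(d)$ colours such that:
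\begin{itemize}
\item[($*$)] for $j\le i$, no reduced path of length $\ell_j$ in $\Theta_j$ has the same oriented letters and the same colours as a different path in $\Theta_i$.
\end{itemize}

Choose $c_i$ uniformly at random. Each pair of distinct paths of length $\ell=\ell_j$ with the same letters gives a bad event, which involves at most $2\ell+2$ vertices. Its probability is at most $q^{-\ell/2}$. Indeed, both paths are embedded, and they differ at every position because they have the same letters.

The graphs $\Theta_j$ with $\ell_j=\ell$ have, in total, a number of vertices at most exponential in $\ell$. A path is determined by its letters and its initial vertex. So each vertex is involved in at most $A^\ell$ bad events of length $\ell$, for some $A=A(d)$. Give these events the weight $(4A)^{-\ell}$. The total weight at a vertex is then at most $1/3$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} applies once $q^{-\ell/2}\le(4A)^{-\ell}(2/3)^{2\ell+2}$ for all $\ell\ge1$, which holds for large $q$. Thus $c_i$ exists, and it can be found by a finite search.

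Colour a vertex $v$ of level $n$ by $(i(n)\bmod3,\ c_{i(n)-1}(v),\ c_{i(n)}(v))$. If $n=n_0$, also record $v$ itself. This uses at most $3q^2+n_0^3\le n_0^4$ colours.

A reduced path of length $\ell_{i(n)}$ starting at level $n$ lies in some $\Theta_i$ with $i\le i(n)$. Consider a second path with the same image in $K$. By the first coordinate of the colour, the difference of the values of $i(\cdot)$ is constant along the two paths. So the second path lies in some $\Theta_{i'}$, and its $c_{i'}$-colours are the $c_i$-colours of the first. By ($*$) the two paths coincide. Pieces starting at level $n$ thus have length at most $(\kappa\log n)/100$. The standard ball about a vertex of level $n$ lies in levels $\le2n$, so (2) follows.
\end{proof}

\subsection*{Sheets}

Let $E\to\bar E$ be any connected normal covering. Put $\Lambda=\pi_1(K)/\ncl{\pi_1(E)}$, and let $X\to K$ be the covering with group $\Lambda$. The map $E\to K$ lifts to $X$. The images of these lifts are called \emph{sheets}.

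\begin{lemma}\label{lem:sheets}
The lifts $E\to X$ are embeddings, and the sheets cover $X$. The deck group of $E$ embeds in $\Lambda$ as the stabilizer of a sheet. Distinct sheets through a vertex send it to distinct vertices of $\bar E$.

For any vertex $o\in X$, the sheets can be well-ordered as $(C_\alpha)$ in such a way that
\[T_\alpha=C_\alpha\cap X_\alpha,\qquad\text{where }X_\alpha=\{o\}\cup\bigcup_{\nu<\alpha}C_\nu,\]
is a non-empty tree in which every reduced path is a concatenation of at most five pieces.
\end{lemma}

We need some terminology for such an ordering. The sheet $C_\alpha$ \emph{owns} its vertices and edges outside $T_\alpha$. Every edge, and every vertex except $o$, has exactly one owner. Let $\Omega_\alpha\subset C_\alpha$ be the standard ball about a chosen vertex of $T_\alpha$. It is a tree. By Lemma \ref{lem:colour}, it contains everything in $C_\alpha$ which is reached from $T_\alpha$ by at most two pieces or edges.

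The \emph{parent edge} of a vertex $x\in\Omega_\alpha\setminus T_\alpha$ is the first edge of the path in $\Omega_\alpha$ from $x$ to $T_\alpha$. Other vertices have no parent edge. A path is \emph{descending} if it leaves each of its vertices, except the last, along the parent edge. A path is a \emph{valley} if it has the form $\gamma_-\gamma_0\gamma_+$, where
\begin{itemize}
\item $\gamma_-$ and the reverse of $\gamma_+$ are descending, and
\item $\gamma_0$ is constant, or all its edges and vertices have the same owner.
\end{itemize}
We prove the next statement together with Lemma \ref{lem:sheets}.

\begin{lemma}\label{lem:valley}
The ordering can be chosen so that every reduced path in every $T_\alpha$ is a valley.
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem:sheets} and \ref{lem:valley}]
We build graphs $X_\alpha$ immersed in $K$, starting from $\{o\}$ and attaching copies $C_\alpha$ of $E$. At the end we identify their union with $X$.

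Each $C_\nu$ with $\nu<\alpha$ covers $\bar E$, so it is a component of the fibre product $X_\alpha\times_K\bar E$. Call the other components \emph{unfinished}. We show below that an unfinished component $T$ is a tree which embeds in $X_\alpha$ and in $\bar E$, and whose reduced paths are valleys with at most five pieces. We can then \emph{finish} $T$ by lifting it to $E$ and setting $X_{\alpha+1}=X_\alpha\cup_TE$. The new graph still immerses in $K$, because $T$ is a whole component of the fibre product.

We proceed in generations. Put $X^{(0)}=\{o\}$. In generation $g\ge1$, run through the countably many vertices of $X^{(g-1)}\times_K\bar E$. For each of them, finish its component in the current fibre product if this is still necessary. Call the resulting union $X^{(g)}$.

Suppose that all attachments before $\alpha$ had the required properties, and let $T$ be unfinished. A reduced path $\gamma$ in $T$ is also reduced in $X_\alpha$. Any subpath of $\gamma$ which lies in some $C_\nu$ is a piece, since $T$ and $C_\nu$ give two different lifts to $\bar E$.

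\emph{Step 1: $\gamma$ is a valley.} Let $C_\nu$ be the latest owner of an edge of $\gamma$. Consider a maximal subpath whose edges and interior vertices are owned by $C_\nu$. Each of its ends lies in $T_\nu$ or is an end of $\gamma$. If an end lies in $T_\nu$, the subpath lies in the tree $\Omega_\nu$. Then its other end is not in $T_\nu$, and it descends to $T_\nu$. So either all of $\gamma$ is owned by $C_\nu$, or each such subpath is a descending initial segment or an ascending final segment. Remove these segments and use induction on the length.

\emph{Step 2: if $C_\nu$ has generation $g$, a descending path starting in $C_\nu$ stays in $C_\nu$ until it reaches $X^{(g-1)}$.} Parent edges of vertices owned by $C_\nu$ lie in $C_\nu$. So let $x\in T_\nu\setminus X^{(g-1)}$. By construction, $T_\nu$ meets $X^{(g-1)}$. A shortest path in $T_\nu$ from $x$ to $X^{(g-1)}$ is a valley, and only its last vertex lies in $X^{(g-1)}$. Hence its parts $\gamma_+$ and $\gamma_0$ are constant. So the path is descending, and the parent edge of $x$ lies in $T_\nu$.

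\emph{Step 3: $\gamma$ has at most five pieces.} Let $g$ be the current generation. The image of $T$ does not meet $X^{(g-2)}$, since all components over that graph are finished. (We put $X^{(-1)}=\emptyset$.) By Step 2, each of $\gamma_-$ and $\gamma_+$ has at most two pieces, and $\gamma_0$ has at most one. By Lemma \ref{lem:colour}, $\gamma$ projects into a standard ball of $\bar E$. So $T$ is a tree and embeds in $\bar E$.

\emph{Step 4: $T$ embeds in $X_\alpha$.} Otherwise some reduced path in $T$ maps onto a simple cycle. Let $C_\nu$ be the latest owner of an edge of this cycle. Take a maximal arc of the cycle whose edges and interior vertices are owned by $C_\nu$. It consists of at most two pieces, and it is closed or has both ends in $T_\nu$. In either case we obtain a cycle in a standard ball, which is impossible.

This completes the construction. Let $X'=\bigcup_gX^{(g)}$. All components of $X'\times_K\bar E$ are finished. Since $\bar E\to K$ is onto, the immersion $X'\to K$ is a covering. Since $E\to\bar E$ is normal, every lift to $X'$ of a loop from $E$ is closed. The copies of $E$ were attached along trees, so such loops generate $\pi_1(X')$. Hence $X'=X$.

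The $C_\alpha$ are the components of $X\times_K\bar E$. They have distinct images in $X$, so they are exactly the sheets. The group $\Lambda$ is the deck group of $X\times_K\bar E\to\bar E$, and the stabilizer of a component is the deck group of that component. This gives the remaining assertions.
\end{proof}

\begin{corollary}\label{cor:asph}
If $D$ is the deck group of $E\to\bar E$, then the homotopy pushout $K\cup_{\bar E}BD$ is a model for $B\Lambda$.
\end{corollary}

\begin{proof}
Its covering with group $\Lambda$ is $X$ with a mapping cylinder of $E\to ED$ attached along each sheet. This space is built by successively attaching contractible complexes along the trees $T_\alpha$. So it is contractible.
\end{proof}

\subsection*{Finite groups on the edges}

For an edge $e$ of $\bar E$ in level $n$ with letter $\mathtt a,\mathtt b,\mathtt c,\mathtt h$ or $\mathtt k$, let $\omega(e)\in H$ be
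\[a,\quad b,\quad a^{2^{n-n_0}},\quad h_n\quad\text{or}\quad h_{n-n_0},\]
respectively. Put $\omega(e)=1$ for all other edges.

From now on, $E$ is the covering of $\bar E$ with vertices $(h,v)$, $h\in H$, and edges $(h,e)$ from $(h\omega(e),e_-)$ to $(h,e_+)$. It is connected, because the edges with $\omega=1$ connect $\bar E$ and the values of $\omega$ generate $H$. We identify $E$ with a sheet of $X$, so that $H\subset\Lambda$.

Put $k=\lfloor n_0^{1/4}\rfloor$ and $L=\F_2^k$.

\begin{lemma}\label{lem:code}
There is a computable family of linear maps $f_e\colon L\to W_n$, where $e$ is an edge of $\bar E$ and $n$ is the level of $e_+$, with the following properties. Put $f_{(h,e)}=h\circ f_e$.
\begin{enumerate}
\item For each standard ball $\Omega\subset E$, the maps attached to its edges define an injection $\bigoplus_{e\subset\Omega}L\to W$.
\item For each $n$ and each non-trivial character $\chi$ of $W_n$, there are at most $|Y_n|/4$ mixing edges $e$ in level $n$ for which $\chi\circ f_e$ is trivial.
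\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $f_e$ independently and uniformly. By equivariance, it suffices to check (1) for one ball over each vertex of $\bar E$. Such a ball embeds in $\bar E$. If its centre has level $n$, a given non-zero vector is sent to $0$ with probability at most $2^{-n/2}$. So the failure probabilities for (1) at level $n$ sum to at most $n^32^{k\sqrt n-n/2}$, where $k\le n^{1/4}$.

The character $\chi\circ f_e$ is trivial with probability $2^{-k}$, independently for the $2d|Y_n|$ mixing edges. So (2) fails at level $n$ with probability at most $2^n2^{2d|Y_n|}2^{-k|Y_n|/4}\le2^{-n}$.

For large $n_0$, the sum of all these probabilities is less than $1$. Each bad event depends on finitely many $f_e$, and the tails of the sum have computable bounds. So, after fixing finitely many $f_e$, the sum of the conditional probabilities is a computable real number. We can therefore choose the $f_e$ one at a time, computably, keeping this sum below $1$. Then no bad event occurs.
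\end{proof}

\begin{definition}
Let $G$ be the quotient of $\Lambda*_H(W\rtimes H)$ by the relations $\lambda f_e(l)\lambda^{-1}=f_{e'}(l)$, for all $l\in L$, $\lambda\in\Lambda$ and edges $e,e'$ of $E$ with $\lambda e=e'$.
\end{definition}

Then $G=V\rtimes\Lambda$, where $V$ has the following description. Each sheet $C=\lambda E$ carries a copy $W_C=\lambda W\lambda^{-1}$ of $W$, and each edge $\lambda e$ of $C$ carries the homomorphism $\lambda f_e\lambda^{-1}\colon L\to W_C$. The group $V$ is the free product of the $W_C$, modulo identification of the homomorphisms carried by the same edge of $X$.

For an edge $e$ of $X$, let $q_e\in\R[V]$ be the image of the averaging projection of $L$. A vertex of $X$ can have many edges with the same letter. The next lemma shows that their projections are almost orthogonal.

\begin{lemma}\label{lem:free}
Let $e\ne e'$ be edges of $X$ with the same letter, and with $e_-=e'_-$ or $e_+=e'_+$. Then they define an injection $L*L\to V$. Consequently $\|\sum q_e\|\le2$, where the sum runs over all edges with a given letter and a given initial vertex, or a given terminal vertex.
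\end{lemma}

\begin{proof}
Order the sheets as in Lemmas \ref{lem:sheets} and \ref{lem:valley}, with the common vertex as $o$. No sheet contains both $e$ and $e'$. We construct a left inverse $\Phi\colon V\to L*L$, one sheet at a time. Call the composite $L\to L*L$ attached to an edge its \emph{value}. We require:
\begin{itemize}
\item $\Phi$ maps each $W_{C_\alpha}$ into one of the two free factors;
\item the values of $e$ and $e'$ are the inclusions of the first and the second factor;
\item every other edge of $\Omega_\alpha$ owned by $C_\alpha$ has trivial value.
\end{itemize}
In particular, all parent edges other than $e$ and $e'$ have trivial value. At stage $\alpha$, the earlier choices and these requirements prescribe values exactly on the edges of $\Omega_\alpha$. By Lemma \ref{lem:code}(1), we can define $\Phi$ on $W_{C_\alpha}$ provided that the prescribed values lie in a single factor.

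Suppose first that $o\in T_\alpha$. Every valley ending at $o$ is descending, so all edges of $T_\alpha$ are parent edges. Hence at most one prescribed value is non-trivial.

Suppose now that $o\notin T_\alpha$, so that $C_\alpha$ contains neither $e$ nor $e'$. Two edges of $T_\alpha$ with non-trivial values are the first and last edges of a valley. They are not parent edges, so this valley equals its middle part $\gamma_0$. The two edges therefore lie in the same earlier sheet, and their values lie in the same factor. This completes the construction of $\Phi$.

In the regular representation of $L*L$, the product $q_eq_{e'}$ is $2^{-k}$ times an off-diagonal block of the adjacency operator of the Bass--Serre tree. This tree is $2^k$-regular, so $\|q_eq_{e'}\|\le2^{1-k/2}$. The sum $\sum q_e$ has at most $n_0^4$ terms, and its norm is that of the matrix $(q_eq_{e'})_{e,e'}$. This norm is at most $1+n_0^4\,2^{1-k/2}\le2$.
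\end{proof}

\subsection*{Approximating the swindle}

Let $X^0$ and $K^0$ denote the vertex sets, and put $\cH=\ell^2(X^0)\otimes\ell^2V$. Choose representatives $x_i$, $i\in K^0$, of the $\Lambda$-orbits in $X^0$. By Lemma \ref{lem:colour}(1), we can include all vertices of $\{1\}\times Y_{n_0}$ among them. The bijection $(\lambda x_i,v)\mapsto(i,\lambda^{-1}v)$ identifies $\cH$ with $\R^{K^0}\otimes\ell^2G$. Thus $\cA=M_{K^0}(C^*_rG)$ acts faithfully on $\cH$.

For each letter $g$ put
\[U_g=\sum_{e\subset X\text{ with letter }g}|e_+\rangle\langle e_-|\otimes q_e.\]
The orbit of an edge $e$ from $\lambda x_j$ to $x_i$ contributes the matrix entry $q_e\lambda$ in position $(i,j)$. So $U_g\in\cA$. We also put
\[\mathsf M=\frac1{4d}\sum_{g\text{ mixing}}(U_g+U_g^*),\qquad U_{\mathtt s}=U_{\mathtt s_0}+\frac1{\sqrt{27}}\sum_{j=1}^{27}U_{\mathtt s_j}.\]

Order the sheets, using a vertex $o$ whose colour does not come from level $n_0$. For $\lambda\in\Lambda$ and $n\ge n_0$, the \emph{block} $B_{\lambda,n}=\lambda(\{1\}\times Y_n)$ lies in the sheet $C_\alpha=\lambda E$. Put $B^\circ_{\lambda,n}=B_{\lambda,n}\setminus T_\alpha$. These sets partition $X^0\setminus\{o\}$. If $\Omega_\alpha$ meets level $n$, it has at most $\sqrt{2n}$ vertices. Therefore
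\begin{equation}\label{eq:small}
|B_{\lambda,n}\cap\Omega_\alpha|\le\sqrt{2/d}\;|B_{\lambda,n}|.
\end{equation}
A vertex of $B_{\lambda,n_0}$ lies in only one sheet, so $B^\circ_{\lambda,n_0}=B_{\lambda,n_0}$.

Write $\ell^2G=\bigoplus_\lambda\ell^2V$ by means of $(\lambda,v)\mapsto\lambda^{-1}v$. Then $p_n$ acts on the summand $\lambda$ as $\lambda p_n\lambda^{-1}$. An element $h\in H$ maps the summand $\lambda h$ identically onto the summand $\lambda$. Let $\xi_{\lambda,n}$ be the normalized characteristic function of $B^\circ_{\lambda,n}$. Define an isometry
\[J\colon\cK=\bigoplus_{\lambda,n}\lambda p_n\lambda^{-1}\ell^2V\to\cH,\qquad J\eta=\xi_{\lambda,n}\otimes\eta\ \text{ on the summand }(\lambda,n).\]
In the next proposition, $\approx$ means that the norm of the difference tends to $0$ as $d\to\infty$.

\begin{proposition}\label{prop:approx}
The operators $\mathsf M$ and $U_g$ are bounded independently of $d$. Moreover:
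\begin{enumerate}
\item $\mathsf M\approx\mathsf M^\circ$ for a self-adjoint operator $\mathsf M^\circ$ with $\mathsf M^\circ J\approx J$ and $\mathsf M^\circ\le1-\frac\varepsilon2+\frac\varepsilon2JJ^*$;
\item $J^*U_gJ\approx\mathsf a,\mathsf b,\mathsf c,\mathsf h,\mathsf s$ for $g=\mathtt a,\mathtt b,\mathtt c,\mathtt h,\mathtt s$, respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
Call an edge \emph{inner} if its owner also owns both of its ends. Any other edge owned by $C_\alpha$ lies in the tree $\Omega_\alpha$ and has exactly one end in $T_\alpha$. It is the parent edge of its other end, which we call its \emph{child}. Distinct non-inner edges have distinct children.

Consider a set of non-inner edges with at most $m$ different letters. Let $S$ be the sum over this set of $|y\rangle\langle x|\otimes q_e$, where $x$ is the child of $e$ and $y$ is its other end. Then $SS^*$ is diagonal, and its entry at $y$ is a sum of projections $q_e$ of edges at $y$. Lemma \ref{lem:free} gives
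\begin{equation}\label{eq:forest}
\|S\|\le2\sqrt m .
\end{equation}

Let $U_g^\circ$ and $\mathsf M^\circ$ be the parts of $U_g$ and $\mathsf M$ given by inner edges. The inner edges with a given letter define a partial bijection of $X^0$, so $\|U^\circ_g\|\le1$ for each letter $g$. We can write $U_g=U_g^\circ+S_1+S_2^*$, with $S_1$ and $S_2$ as above and $m=1$. This gives the uniform bounds.

(1) By \eqref{eq:forest} with $m=2d$, we have $\|\mathsf M-\mathsf M^\circ\|\le\sqrt{2/d}$. The operator $\mathsf M^\circ$ vanishes at $o$ and preserves each $\ell^2(B^\circ_{\lambda,n})\otimes\ell^2V$. Its coefficients there come from the finite abelian group $\lambda W_n\lambda^{-1}$. Decompose $\ell^2V$ according to the characters $\chi$ of this group.

If $\chi$ is trivial, we obtain the compression of $\mathsf M_n$ to $B^\circ_{\lambda,n}$. By \eqref{eq:gap} it is at most $1-\varepsilon+\varepsilon|\xi_{\lambda,n}\rangle\langle\xi_{\lambda,n}|$. By \eqref{eq:small} it fixes $\xi_{\lambda,n}$ up to an error $O(d^{-1/4})$.

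If $\chi$ is non-trivial, we obtain a matrix whose entries lie between $0$ and those of $\mathsf M_n$. By Lemma \ref{lem:code}(2) it is supported on at most $|Y_n|/2$ vertices. The compression of $\Pi_n$ to these vertices has norm at most $1/2$. So \eqref{eq:gap}, applied to the absolute value of a vector, bounds this matrix by $1-\varepsilon/2$. This proves (1).

(2) The children owned by $C_\alpha$ lie in $\Omega_\alpha$. Hence $S_1J\approx0$ and $S_2J\approx0$, by \eqref{eq:small} and \eqref{eq:forest}. So we may replace $U_g$ by $U_g^\circ$.

For $g=\mathtt a,\mathtt b,\mathtt c,\mathtt h$, the edges of the sheet $\lambda E$ with letter $g$ ending in $B_{\lambda,n}$ form a bijection from $B_{\lambda\omega,n}$, where $\omega$ is their common value of $\omega(e)$. For $g=\mathtt s$, they form a map $B_{\lambda,n+1}\to B_{\lambda,n}$. This map is either bijective, with weight $1$ in $U_{\mathtt s}$, or $27$-to-one, with weight $1/\sqrt{27}$.

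In all cases $q_e\ge\lambda p_n\lambda^{-1}$. Since $\omega$ commutes with $p_n$ and $p_{n+1}\le p_n$, the projection $q_e$ acts as the identity on the source summand of $\cK$. So $J^*U_g^\circ J$ is the asserted operator, multiplied on each summand by a scalar. By \eqref{eq:small}, these scalars are $1+O(d^{-1/2})$, uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
We indicate the dependence on $d$ by a subscript, and consider
\[\cA_\infty=\prod_d\cA_d\Big/\bigoplus_d\cA_d\ \subset\ \prod_d\mathbb B(\cH_d)\Big/\bigoplus_d\mathbb B(\cH_d).\]
By Proposition \ref{prop:approx}(1), the class of $(\mathsf M_d)$ is the identity on the class of $(J_dJ_d^*)$ and is at most $1-\varepsilon/2$ on its complement. So the class of $(J_dJ_d^*)$ lies in $\cA_\infty$, by continuous functional calculus. By Proposition \ref{prop:approx}(2), the classes of $J\mathsf aJ^*$, $J\mathsf bJ^*$, $J\mathsf cJ^*$, $J\mathsf hJ^*$ and $J\mathsf sJ^*$ lie in the corresponding corner of $\cA_\infty$. They satisfy (R).

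On the first summand $p_{n_0}\ell^2G$ of $\cK$ we have $J\eta=\zeta\otimes\eta\in\R^{K^0}\otimes\ell^2G$, for a fixed unit vector $\zeta$. This follows from $B^\circ_{\lambda,n_0}=B_{\lambda,n_0}$ and our choice of orbit representatives. So $[\mathsf a;P]$ and $[\mathsf a;RP]$ are induced by the homomorphisms
\[C^*\Z^2\to\cA_d,\qquad x\mapsto|\zeta\rangle\langle\zeta|\otimes xp,\]
with $p=p_{n_0}$ and $p=r_{n_0}$, respectively. Write $\beta\cdot p\in\KO_2(C^*_rG_d)$ for the image of $\beta$ under $x\mapsto xp$.

By Lemma \ref{lem:swindle}, the two resulting classes in $\KO_2(\prod\cA_d)$ come from $\bigoplus\KO_2(\cA_d)$. Hence $\beta\cdot p_{n_0}=\beta\cdot r_{n_0}=0$ for all large $d$. Fix such a $d$. By \eqref{eq:halve} we have $\beta\cdot r_n=2\,\beta\cdot r_{n+1}$, so $\beta\cdot r_n=0$ for $n\le n_0$. Since $1=p_{n_0}+\sum_{n<n_0}r_n$, the image of $\beta$ in $\KO_2(C^*_rG)$ is zero.

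We now produce the filling triple. Let $\hat H=\langle\hat a,\hat b\rangle\times H_0$, where the first factor is free, and put $\mu=[\hat a,\hat b]$. Then $(\hat H,H_0,\mu)$ fills to $H$. Replacing $a,b$ by $\hat a,\hat b$ in the definition of $\omega$ gives a connected normal covering of $\bar E$ with group $\hat H$. Lemma \ref{lem:sheets} yields a group $\hat\Lambda\supset\hat H$. By Corollary \ref{cor:asph}, applied to both coverings,
\[B\hat\Lambda\cup_{BH_0\times S^1}(BH_0\times D^2)\simeq K\cup_{\bar E}\bigl(B\hat H\cup_{BH_0\times S^1}(BH_0\times D^2)\bigr)\simeq K\cup_{\bar E}BH\simeq B\Lambda.\]
So $(\hat\Lambda,H_0,\mu)$ fills to $\Lambda$. By Lemma \ref{lem:ops}(1), the triple
\[(\hat G,\pi,\mu)=(V\rtimes\hat\Lambda,\ V\rtimes H_0,\ \mu)\]
fills to $G$.

The group $\hat\Lambda$ is a quotient of $\pi_1(K)$, and it has finitely many orbits on the edges of $X$. The images of the $f_e$ generate $W$, by Lemma \ref{lem:code}(2). Hence $\hat G$ is finitely generated. The graph $\bar E$, its colouring, $\omega$ and the $f_e$ are computable, and $H$ and $\hat H$ have solvable word problem. So the defining relations of $\Lambda$, $\hat\Lambda$, $V$ and $\hat G$ can be enumerated, as can words for generators of $\pi$. This proves Theorem \ref{thm:group}, and with it Theorem \ref{thm:B}.
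\end{proof}

\begin{remark}
The group $\Gamma$ of Theorem \ref{thm:B} has $2$-torsion, and it is not exact by Theorem \ref{thm:A}. We do not know whether there is such an example with $\Gamma$ torsion-free, or with $N$ simply connected.
\end{remark}

\end{document}
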